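\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,microtype}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\Lag}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\codim}{codim}

\title[Completeness of dual leaves]{Completeness of dual leaves\\
in nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Singular Riemannian foliation, dual foliation, nonnegative
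curvature, generating function}

\begin{document}

\begin{abstract}
Wilking conjectured that the dual leaves of a singular Riemannian
foliation on a complete manifold of nonnegative sectional curvature are
complete. We prove the conjecture for all compact manifolds. We also
prove it for open manifolds whenever the curvature is bounded, the leaves
are bounded, or the dual leaves are bounded. In all these cases the dual
foliation is again a singular Riemannian foliation.
\end{abstract}

\maketitle

\section{Introduction}

A singular Riemannian foliation $\F$ on a complete manifold $M$ determines
a second partition of $M$. The dual leaf $L_p^\#$ of a point $p$ consists
of all points that can be reached from $p$ along broken geodesics
perpendicular to the leaves. These sets are immersed submanifolds, but in
general they are neither complete nor equidistant. Nonnegative curvature
is expected to force both properties.

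Wilking showed that in positive curvature a foliation with more than one
leaf has a single dual leaf \cite[Theorem 1]{Wil07}. In nonnegative
curvature he proved that the dual foliation $\F^\#$ is Riemannian if its
leaves are complete \cite[Theorem 2]{Wil07}, and he conjectured that they
always are. He verified this for orbit foliations, for regular foliations
on compact manifolds, and for the fibres of the Sharafutdinov retraction
\cite[Theorem 3]{Wil07}. On symmetric spaces, dual leaves underlie
Lytchak's decomposition of polar foliations \cite{Lyt14}. Silva and
Speran\c ca proved the conjecture for these ambient spaces \cite{SS20};
see \cite{LR22} for an application. To our knowledge, it has remained open
for singular foliations on general compact manifolds. Our first result
resolves this case.

\begin{theoremA}
Let $\F$ be a singular Riemannian foliation on a compact manifold of
nonnegative sectional curvature. Then all dual leaves are complete, and
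$\F^\#$ is a singular Riemannian foliation.
\end{theoremA}

The leaves of $\F$ need not be closed. Compactness of $M$ can be replaced
by a much weaker condition. Write $L_p$ for the leaf through $p$ and
$B_R(\,\cdot\,)$ for the $R$-neighbourhood of a set. We require that
\begin{equation}\label{eq-hyp}
 \sec\ \text{ is bounded on }\ B_R(L_p)\cap B_R(L_p^\#)
 \quad\text{for all }p\in M\text{ and }R>0.
\end{equation}
This holds if the curvature of $M$ is bounded, if the leaves or the dual
leaves are bounded, or if $\F$ is an orbit foliation. The dual leaves of
the Sharafutdinov foliation have constant distance from the soul. Thus
\eqref{eq-hyp} includes all the cases mentioned above.

\begin{theoremB}
Let $M$ be complete with nonnegative sectional curvature, and let $\F$ be
a singular Riemannian foliation satisfying \eqref{eq-hyp}. Let $u$ be a
unit normal vector of $L_p^\#$ at $p$.
\begin{enumerate}
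\item The geodesic with initial velocity $u$ is contained in $L_p$ and is
perpendicular to every dual leaf that it meets.
\item Together with any unit normal vector of $L_p$ at $p$, the vector $u$
spans a totally geodesic immersed flat plane.
\end{enumerate}
Moreover, all dual leaves are complete, and $\F^\#$ is a singular
Riemannian foliation.
\end{theoremB}

We do not prove the conjecture without \eqref{eq-hyp}. A counterexample
would need unbounded leaves, unbounded dual leaves and unbounded curvature
at the same time.

Our starting point is Wiesendorf's proof of hyperpolarity in codimension
two \cite{Wie26}. He constructs vertical vectors that are parallel along
horizontal geodesics and are annihilated by the horizontal Jacobi and
shape operators. An identity for the normal exponential map then shows
that these vectors are preserved by the flows generating the dual leaves,
and hence are normal to them \cite[Section 5]{Wie26}. This last step does
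not require a symmetric space or a polar foliation, and we use it twice.
First, it provides smooth flows on the closed set of unit normals to dual
leaves, also over singular leaves. Second, it allows us to recognize that
this set is invariant under the geodesic flow.

Between these two steps one has to show that $\exp_p(su)$ stays in $L_p$.
Imagine a point that moves horizontally and carries $u$ along by parallel
transport. By Rauch's theorem, its companion $\exp(su)$ moves no faster.
If the companion lies in another leaf, the first point can run directly
away from it in the leaf space, and this leads to a contradiction as $s$
is slowly decreased to zero. This is a form of Perelman's argument for the
soul conjecture \cite{Per94}, which Wilking adapted to regular foliations.
It breaks down at singular leaves, where shortest paths in the leaf space
cannot be prolonged.

We replace distance in the leaf space by the action of broken geodesics,
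with a basic function $\psi$ as initial cost. All critical points of this
action are horizontal, including those that have crossed singular leaves
and no longer minimize. The moving point carries a broken geodesic whose
action is pushed up, and its companion carries one whose action is pushed
down. Brouwer's theorem forces the two to coincide for some initial
choice. This bounds $\psi(p)-\psi(\exp_p(su))$ by a constant independent of
$\psi$, so the difference must vanish. The finite-dimensional action is a
generating function in the spirit of Chaperon \cite{Cha84}. Comparing two
generating functions without discarding nonminimizing branches is an idea
from symplectic topology, see \cite{Vit92,GKS12}. We give direct proofs of
what is needed.

As a consequence, Wilking's duality theorem requires positive curvature at
only one point.

\begin{corollary}
Let $M$ be compact and connected with nonnegative sectional curvature, and
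suppose that all sectional curvatures at some point are positive. Then
every singular Riemannian foliation on $M$ with more than one leaf has a
single dual leaf.
\end{corollary}

\begin{proof}
By Theorem~B(2), the dual leaf through that point has no unit normal
vector there, so it is open. Being complete, it is all of $M$.
\end{proof}

Section~\ref{sec-prelim} collects facts about basic functions and Jacobi
fields. Section~\ref{sec-normal} studies the normal vectors of dual
leaves. The action is introduced in Section~\ref{sec-action} and applied
to leaf closures in Section~\ref{sec-closures}. Section~\ref{sec-flats}
passes from closures to leaves and proves both theorems.

\section{Basic functions and Jacobi fields}\label{sec-prelim}

From now on, $M$ is complete and connected with $\sec\geq0$, and $\F$ is a
singular Riemannian foliation with connected leaves. Condition
\eqref{eq-hyp} is not assumed until the proof of Theorem~B. Vectors in
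$T_pL_p$ are called vertical and vectors in $H_p=\nu_pL_p$ horizontal. The
shape operator of a leaf in direction $w$ is $A_w$.

\subsection{Leaves and their closures}

Leaves are locally equidistant: near a plaque, the distance to it is
locally constant along the other leaves \cite{Mol88}. The closures
$\overline L_p$ are the leaves of a singular Riemannian foliation
\cite{AR17}. They are equidistant closed submanifolds, and they form a
proper metric space $X$. On each closure, $\F$ restricts to a regular
Riemannian foliation with dense leaves.

A function is basic if it is constant on leaves. Each leaf closure has a
tubular neighbourhood of constant radius \cite{MR19}, so cutting off the
squared distance to it gives smooth basic bump functions. By the
Stone--Weierstrass theorem, smooth basic functions with compact support in
$X$ are uniformly dense in $C_0(X)$. The gradient of such a function is
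horizontal. Its length is basic, and therefore bounded.

\subsection{Rauch comparison}

Let $\gamma_u$ be the geodesic with initial velocity $u\in T_pM$, and let
$\phi_s(u)=\gamma_u'(s)$ be the geodesic flow. For $w\in T_pM$, we denote
by $w^u\in T_uTM$ the velocity of the parallel transport of $u$ in
direction $w$. Let $J_w$ be the Jacobi field along $\gamma_u$ with
$J_w(0)=w$ and $J_w'(0)=0$. Then $d\phi_s(w^u)$ has base component
$J_w(s)$ and fibre component $J_w'(s)$.

Suppose that $|u|=1$ and that, for some $k>0$,
\begin{equation}\label{eq-short}
 \sec\leq k\ \text{ along }\gamma_u|_{[0,s_0]},
 \qquad 0<s_0\leq\min\{1,k^{-1/2}\}.
\end{equation}
The solution of the Riccati equation with initial value zero then exists
on $[0,s_0]$ and is negative semidefinite. Hence $|J_w(s)|\leq|w|$ on this
interval, and equality forces $J_w$ to be parallel on $[0,s]$. If
$w\perp u$, then $J_w\perp\gamma_u'$, and so
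\begin{equation}\label{eq-rauch}
 |J_w(s)+a\gamma_u'(s)|^2\leq|w|^2+a^2
 \qquad\text{for }a\in\R,\ 0\leq s\leq s_0.
\end{equation}

\subsection{A convex basic function}

The following variant of the Cheeger--Gromoll construction \cite{CG72}
matters only when $X$ is noncompact.

\begin{lemma}\label{lem-convex}
There is a convex, basic, $1$-Lipschitz function $b$ on $M$ whose closed
sublevel sets have compact image in $X$. For every vertical $u\in T_pM$ we
have $b(\exp_pu)\geq b(p)$.
\end{lemma}

\begin{proof}
If $X$ is compact, take $b=0$. Otherwise fix $o\in M$. For each unit speed
geodesic $c$ from $o$ with $d(o,L_{c(t)})=t$ for all $t\geq0$, put
\[
 b_c(x)=\lim_{t\to\infty}\bigl(t-d(x,L_{c(t)})\bigr).
\]
Shortest segments from $x$ to $L_{c(t)}$ subconverge to a ray. If $\beta$
is its Busemann function, normalized to vanish at $x$ and to increase
along the ray, then $b_c\geq b_c(x)+\beta$. Since $\beta$ is convex
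\cite{CG72}, the function $b_c$ is a supremum of convex functions.

Let $b=\sup_cb_c$. It is convex, basic and $1$-Lipschitz, and $b(o)=0$.
Suppose that $\{b\leq a\}$, with $a\geq0$, has unbounded image in $X$.
Then it contains shortest segments from $o$ to arbitrarily distant leaf
closures, and hence one of the rays $c$. This contradicts $b(c(t))\geq t$.

For vertical $u$, the geodesic $\gamma_u$ agrees to first order with a
curve in $L_p$. Thus the convex function $b\circ\gamma_u$ has derivative
zero at $0$, which gives the last assertion.
\end{proof}

We write $U_c=\{b<c\}$. This set is a union of leaf closures and lies
within bounded distance of any given leaf.

\section{Normal vectors of dual leaves}\label{sec-normal}

For a leaf $L$, let $\eta\colon\nu L\to M$ be the normal exponential map
and $\pi\colon\nu L\to L$ the projection. Consider an open subset of
$\nu L$ that $\eta$ maps diffeomorphically onto its image, and a compactly
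supported vector field on this subset that is tangent to the fibres of
$\pi$. Let $\mathcal C$ be the collection of all fields on $M$ obtained by
pushing such fields forward, and let $\mathcal G$ be the group generated
by their flows. By \cite[Proposition 2.1 and its proof]{Wil07}, the dual
leaves are the orbits of $\mathcal G$, and the fields $g_*Y$ with
$g\in\mathcal G$ and $Y\in\mathcal C$ span their tangent spaces. In
particular, the set $N\subset TM$ of all normal vectors of dual leaves is
closed and consists of vertical vectors.

We identify $TM$ with $T^*M$ and let diffeomorphisms act on it by their
cotangent lifts. Parallel transport along $t\mapsto\exp_q(tv)$, for
$0\leq t\leq1$, is denoted by $P_{q,v}$. The next statement is the
argument of \cite[Propositions 5.1 and 5.2]{Wie26}, applied to a set of
vectors in place of a distribution.

\begin{proposition}\label{prop-criterion}
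Let $\D\subset TM$ be a set of vertical vectors that is invariant under
parallel transport along horizontal geodesics. Suppose that
\begin{equation}\label{eq-kernel}
 R(u,w)w=0\quad\text{and}\quad A_wu=0
 \qquad\text{for all }u\in\D_p,\ w\in H_p.
\end{equation}
If the flow of a field in $\mathcal C$ moves $(q,v)$ to $(q,v')$ in its
chart, then it sends $P_{q,v}u$ to $P_{q,v'}u$ for every $u\in\D_q$.
Moreover, $\D\subset N$.
\end{proposition}

\begin{proof}
A vector $\zeta\in T_{(q,v)}\nu L$ determines a Jacobi field $J$ along
$t\mapsto\exp_q(tv)$ with $J(0)=d\pi(\zeta)$ and $J(1)=d\eta(\zeta)$. The
tangential part of $J'(0)$ is $-A_vJ(0)$. Extend $u\in\D_q$ to a parallel
field $u(t)$. By \eqref{eq-kernel}, the function $\ip{J(t)}{u(t)}$ has
vanishing second derivative and vanishing initial derivative. Therefore
\begin{equation}\label{eq-normal-exp}
 \ip{d\eta(\zeta)}{P_{q,v}u}=\ip{d\pi(\zeta)}{u}.
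\end{equation}
In the chart, $P_{q,v}u$ is thus the covector $\pi^*u$. Such covectors
annihilate the fibres of $\pi$ and are preserved by flows along the
fibres. This proves the first claim.

Every element of $\D$ over the chart has the form $P_{q,v}u$. Hence $\D$
is $\mathcal G$-invariant and annihilates $\mathcal C$. It then
annihilates all the fields $g_*Y$, so $\D\subset N$.
\end{proof}

In \cite{Wie26}, the vanishing of the shape operators comes from periodic
geodesics. Here it comes from Wilking's decomposition of Jacobi fields.
The following lemma is essentially contained in \cite{Wil07}. We include
a proof because we need it for all leaves and all dual leaves.

\begin{lemma}\label{lem-parallel}
The set $\D=N$ satisfies the hypotheses of
Proposition~\ref{prop-criterion}.
\end{lemma}

\begin{proof}
Let $c$ be a horizontal unit speed geodesic from $p$. Let $\mathcal J$ be
the space of Jacobi fields of variations of $c$ through unit speed
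geodesics leaving $L_p$ perpendicularly. It has dimension $\dim M-1$, and
$\ip{J_1'}{J_2}=\ip{J_1}{J_2'}$ on it. By \cite[Corollary 10]{Wil07},
\[
 \mathcal J=\mathcal V\oplus\mathcal P,
\]
where $\mathcal V$ is spanned by the fields that vanish somewhere and
$\mathcal P$ consists of the parallel fields. The product of an element of
$\mathcal J$ with an element of $\mathcal P$ is constant, so the summands
are pointwise orthogonal.

Let $\mathcal J^\#$ be the subspace defined by $J(0)\in T_pL_p^\#$. Since
$L_p$ and $L_p^\#$ are transverse, it has codimension $\codim L_p^\#$. Its
elements arise from variations starting in $L_p\cap L_p^\#$, so they are
everywhere tangent to $L_p^\#$.

Suppose that $J\in\mathcal J$ vanishes at $t_1$. The geodesics of the
variation are perpendicular to every vertical vector field.
Differentiating this relation shows that $J'(t_1)$ is horizontal. Thus $J$
also arises from horizontal geodesics through $c(t_1)$, and it is tangent
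to $L_p^\#$. This gives $\mathcal V\subset\mathcal J^\#$.

The orthogonal complement of $\mathcal P\cap\mathcal J^\#$ in $\mathcal P$
therefore has dimension $\codim L_p^\#$ and is pointwise orthogonal to
$\mathcal J^\#$ and to $c'$. Away from the discrete set of focal times,
$\mathcal J^\#$ and $c'$ span $TL_p^\#$ for dimension reasons. By
continuity, $N$ is spanned along all of $c$ by parallel fields belonging
to $\mathcal J$. For such a field, the Jacobi equation and the initial
condition at $L_p$ give \eqref{eq-kernel}.
\end{proof}

We isolate the property of $N$ that will be propagated by the geodesic
flow. Let $\N$ be a set of vertical unit vectors that is closed in the
unit tangent bundle of $U_c$. We call $\N$ \emph{admissible over $U_c$} if
for every $u\in\N_p$ and $w\in H_p$ there is a smooth vector field $Y$
near $u$ in $TM$ such that
\begin{enumerate}
\item[(A1)] the local flow of $Y$ preserves $\N$, and $Y(u)=w^u$;
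\item[(A2)] if $w$ is tangent to $\overline L_p$, then the integral curve
through $u$ lies over $\overline L_p$ for small times.
\end{enumerate}

\begin{lemma}\label{lem-admissible}
The closure of the unit normal bundle of a dual leaf, restricted to $U_c$,
is admissible over $U_c$.
\end{lemma}

\begin{proof}
By the two preceding results, $\mathcal G$ preserves the lengths of
vectors in $N$. It therefore preserves the unit normal bundle of a dual
leaf and its closure, which lies in $N$.

Given $u$ and $w\neq0$ at $p$, choose a curve $v(t)$ in $H_p$ with
$v(0)=0$ and $v'(0)=w$. The slice $\exp_pH_p$ is transverse to
$\overline L_p$ at $p$. If $w$ is tangent to $\overline L_p$, we can thus
arrange that $\exp_pv(t)\in\overline L_p$. Near $t=0$, this curve is an
integral curve of a field in $\mathcal C$. Let $Y$ be its cotangent lift.
By Proposition~\ref{prop-criterion}, the integral curve of $Y$ through $u$
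is $P_{p,v(t)}u$, and its initial velocity is $w^u$. For $w=0$, take $Y=0$.
\end{proof}

\section{The action of broken geodesics}\label{sec-action}

Let $E=TM\oplus\dots\oplus TM$, with $m$ summands and the Levi-Civita
connection. For a function $S(t,x,v)$ with $v\in E_x$, we write $S_t$ for
its time derivative, and $S_x$ and $S_v$ for the base and fibre components
of its gradient.

\begin{lemma}\label{lem-action}
Let $\psi$ and $W$ be smooth compactly supported functions on $M$, and let
$\Lambda\geq\sup|\nabla\psi|+\sup|\nabla W|$. For large $m$, there is a
smooth function $S$ on $(0,1]\times E$ with the following properties.
\begin{enumerate}
\item The function $S-t|v|^2/2m$ is bounded, and
\[
 S(t,x,0)=\psi(x)-tW(x),\qquad
 S(t,x,v)\geq\psi(x)-t\bigl(\tfrac12\Lambda^2+\sup|W|\bigr).
\]
\item At a point with $S_v=0$, the vector $\xi=S_x$ satisfies
$|\xi|\leq\Lambda$ and
\begin{gather}
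 \bigl|S_t+\tfrac12|\xi|^2+W(x)\bigr|\leq1,\label{eq-hj}\\
 \tfrac12|\xi|^2+W(x)\leq\tfrac12|\nabla\psi(x_0)|^2+W(x_0)+1
 \label{eq-energy}
\end{gather}
for some $x_0$ with $d(x,x_0)\leq\Lambda$. If $\nabla\psi$ and $\nabla W$
are horizontal on $\overline B_\Lambda(x)$, then $\xi$ is horizontal.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau=t/m$ and $S^0=\psi$. Define recursively
\[
 S^j(x;v_1,\dots,v_j)=\tau\bigl(\tfrac12|v_j|^2-W(x)\bigr)
   +S^{j-1}\bigl(\exp_x(-\tau v_j);Pv_1,\dots,Pv_{j-1}\bigr),
\]
where $P=P_{x,-\tau v_j}$, and set $S=S^m$. The recursion produces a
broken geodesic with vertices $x_m=x,x_{m-1},\dots,x_0$. Regarding $v_j$
as a vector at $x_j$, we have
\[
 S=\psi(x_0)+\tau\sum_{j=1}^m\bigl(\tfrac12|v_j|^2-W(x_j)\bigr).
\]
Since $\psi(x_0)\geq\psi(x)-\Lambda\tau\sum|v_j|$, this gives (1).

Let $K$ be the union of the supports of $\psi$ and $W$. Take $m$ so large
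that $\Lambda/m$ is smaller than the injectivity radius on
$\overline B_\Lambda(K)$. If $S_v=0$, then the fibre gradient of each
$S^j$ vanishes at the corresponding point. Let $\xi_j$ be its base
gradient, so that $\xi_0=\nabla\psi(x_0)$. We claim that
\begin{equation}\label{eq-steps}
 Pv_j=\xi_{j-1},\qquad \xi_j=v_j-\tau\nabla W(x_j).
\end{equation}
Assume this for smaller indices, so that $|\xi_{j-1}|\leq\Lambda$.
Differentiating $S^j$ with respect to $v_j$ gives $v_j=B^*\xi_{j-1}$, where
$B=d(\exp_{x_j})_{-\tau v_j}$. Pairing with $v_j$ yields
$|v_j|\leq|\xi_{j-1}|$. If $x_0\notin K$, all these vectors vanish and $B$
is the identity. Otherwise $x_j\in\overline B_\Lambda(K)$, and $B$ is
invertible by the choice of $m$. The Gauss lemma gives $B^*Pv_j=v_j$, and
the first identity follows. We may now use the vertices as local
coordinates, in which
\[
 S^j=\psi(x_0)+\sum_{i=1}^j
     \Bigl(\frac{d(x_{i-1},x_i)^2}{2\tau}-\tau W(x_i)\Bigr).
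\]
Differentiation in $x_j$ proves the second identity.

By \eqref{eq-steps}, we have $|\xi_j|\leq\Lambda$, and the broken geodesic
has length at most $\Lambda$. Geodesics that start horizontally remain
horizontal, so \eqref{eq-steps} also proves the last claim of (2).

Finally, put $e_j=\frac12|\xi_j|^2+W(x_j)$. Then
\[
 e_j-e_{j-1}=W(x_j)-W(x_{j-1})-\tau\ip{v_j}{\nabla W(x_j)}+O(\tau^2)
 =O(\tau^2),
\]
with constants depending only on $\Lambda$ and $W$. Thus
$e_j=e_0+O(1/m)$ for all $j$. As $S_v=0$, the time derivative may be
computed with the vertices held fixed. This gives
\[
 S_t=-\frac1m\sum_{j=1}^m\bigl(\tfrac12|v_j|^2+W(x_j)\bigr)=-e_m+O(1/m).
\]
For large $m$ we obtain \eqref{eq-hj} and \eqref{eq-energy}.
\end{proof}

\section{Geodesics in leaf closures}\label{sec-closures}

The following proposition is the main step. Its proof does not distinguish
between regular and singular leaves. The potential $W$ in the proof only
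serves to keep the moving point inside $U_c$, and on a compact manifold it
may be taken constant.

\begin{proposition}\label{prop-closure}
Let $\N$ be admissible over $U_c$, and suppose that \eqref{eq-short} holds
for every $u\in\N$. Then $\gamma_u(s)\in\overline L_p$ for all $u\in\N_p$
and $0\leq s\leq s_0$.
\end{proposition}

\begin{proof}
Suppose that $y_0=\gamma_{u_0}(s)\notin\overline L_p$ for some
$u_0\in\N_p$ and $s\leq s_0$. Choose $b(p)<c_1<c_2<c$ and a smooth basic
function $\psi$, supported in $U_{c_1}$, with
\[
 \psi(p)=20,\qquad\psi(y_0)=0.
\]
Let $\theta$ be a continuous nondecreasing function that equals
$-\frac12\sup|\nabla\psi|^2$ on $(-\infty,c_1]$ and vanishes on
$[c_2,\infty)$. Choose a smooth basic function $W$, with compact support
in $X$, such that $|W-\theta\circ b|\leq1$. Together with
Lemma~\ref{lem-convex}, this gives
\begin{equation}\label{eq-potential}
\begin{gathered}
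 \tfrac12|\nabla\psi|^2+W\leq1,\qquad
 W\geq-1\ \text{ outside }U_{c_2},\\
 W(\exp_xu)\geq W(x)-2\ \text{ for vertical }u\in T_xM.
\end{gathered}
\end{equation}

Put $\Lambda=\sup|\nabla\psi|+\sup|\nabla W|+2$. Multiply $\psi$ and $W$
by a compactly supported cutoff that equals one on $B_{2\Lambda+3}(p)$. If
its gradient is small enough, Lemma~\ref{lem-action} applies to the
products with this $\Lambda$. We keep the names $\psi$ and $W$, and use
\eqref{eq-potential} and the horizontality of their gradients only inside
that ball. Let $S$ be the resulting function and put $\omega=\sup|W|$.
Choose $0<t_0\leq\frac12$ with $t_0(\frac12\Lambda^2+\omega)\leq1$. Then
\begin{equation}\label{eq-initial}
 S(t_0,p,z)\geq19\ \text{ for all }z\in E_p,\qquad S(t_0,y_0,0)\leq1.
\end{equation}

For $t_0\leq t\leq1$, let $\sigma(t)=s(1-t)/(1-t_0)$, so that
$|\sigma'|\leq2$. Given a curve $(u(t),v(t))$ in $TM\oplus E$ with base
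curve $x(t)$, define
\[
 y(t)=\exp_{x(t)}\bigl(\sigma(t)u(t)\bigr),\qquad
 \Lag(t)=\tfrac12|y'(t)|^2-W(y(t)).
\]
We also fix the constants
\[
 C_0=\tfrac12(\Lambda+3)^2+\omega+3,\qquad C_1=C_0+\omega+10.
\]

\smallskip
\noindent\emph{Raising the action along $x$.}
Consider the compact set
\[
 \mathcal K=\bigl\{(t,u,v)\bigm| t_0\leq t\leq1,\ u\in\N_x,\
 d(p,x)\leq\Lambda+1,\ b(x)\leq c_2,\ S(t,x,v)\leq C_1\bigr\}.
\]
We construct a smooth, compactly supported, time-dependent vector field
$Z$ on $TM\oplus E$ whose trajectories satisfy
\begin{alignat}{2}
 |x'|<\Lambda+1,\quad|y'|&<\Lambda+3&\qquad&\text{whenever }u\in\N,
 \label{eq-speed}\\
 \frac d{dt}S(t,x,v)&>\Lag-9&&\text{on }\mathcal K.\label{eq-raise}
\end{alignat}
We first do this near a given point of $\mathcal K$. There are three cases.

If $S_v\neq0$, keep $u$ fixed and move $v$ by a large multiple of $S_v$.
Then $x'=0$ and $|y'|\leq2$, and \eqref{eq-raise} holds.

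If $S_v=0$ and $b(x)<c_2$, then $\xi=S_x$ is horizontal. Move $u$ by a
field $Y$ as in (A1) with $Y(u)=\xi^u$, and move $v$ by parallel
transport. At the given point we have $x'=\xi$ and
$y'=J_\xi(\sigma)+\sigma'\gamma_u'(\sigma)$. Since $\xi\perp u$,
inequality \eqref{eq-rauch} gives $|y'|^2\leq|\xi|^2+4$, and
\eqref{eq-speed} follows. By \eqref{eq-potential} and \eqref{eq-hj},
\[
 \Lag\leq\tfrac12|\xi|^2-W(x)+4,\qquad
 \frac{dS}{dt}=S_t+|\xi|^2\geq\tfrac12|\xi|^2-W(x)-1.
\]

If $S_v=0$ and $b(x)=c_2$, take the zero field. Here \eqref{eq-energy} and
\eqref{eq-potential} give $\frac12|\xi|^2\leq3$. Hence
$dS/dt=S_t\geq-W(x)-4$, whereas $\Lag\leq-W(x)+4$.

In each case the strict inequalities persist on a neighbourhood. In the
second case we choose this neighbourhood over $U_{c_2}$. The quantities
$x'$, $y'$ and $dS/dt$ are affine in the vector field, and $\Lag$ is
convex in it. Both conditions are therefore preserved by convex
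combinations, and the zero field satisfies \eqref{eq-speed}. We obtain $Z$
by combining finitely many local fields with nonnegative cutoff functions
whose sum is at most one, and equals one on $\mathcal K$.

By Bony's theorem \cite{Bon69}, a smooth field preserves a locally closed
set if and only if it is orthogonal to all exterior normals of that set.
This condition is linear, so $Z$ preserves the condition $u\in\N$. Also,
$x'=0$ outside $U_{c_2}$.

For $z\in E_p$, let $(u_z(t),v_z(t))$ be the trajectory starting at
$(u_0,z)$ at time $t_0$, with associated $x_z$, $y_z$ and $\Lag_z$. It
satisfies $u_z\in\N$, $b(x_z)\leq c_2$ and $d(p,x_z)\leq\Lambda+1$. Thus
it lies in $\mathcal K$ whenever $S\leq C_1$. Note that
\[
 y_z(t_0)=y_0,\qquad y_z(1)=x_z(1).
\]

\smallskip
\noindent\emph{Lowering the action along $y$.}
At a point $(t,y,\hat v)$ with $S_v=0$, inequality \eqref{eq-hj} gives
\[
 S_t+\ip{S_x}{\zeta}\leq\tfrac12|\zeta|^2-W(y)+1
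 \qquad\text{for all }\zeta\in T_yM.
\]
By compactness, there is $\kappa>0$ such that
\[
 S_t+\ip{S_x}{\zeta}-\kappa|S_v|^2<\tfrac12|\zeta|^2-W(y)+2
\]
whenever $t_0\leq t\leq1$, $d(p,y)\leq\Lambda+2$, $|\zeta|\leq\Lambda+3$
and $S\leq C_0+1$. Along $y_z$, solve
\[
 \nabla_t\hat v_z=-\kappa S_v(t,y_z,\hat v_z),\qquad\hat v_z(t_0)=0.
\]
As long as $S\leq C_0+1$, its derivative along the solution is less than
$\Lag_z+2$. By \eqref{eq-initial} and \eqref{eq-speed}, its value then
never exceeds $C_0$. In view of Lemma~\ref{lem-action}(1), the solution
exists up to time one, is bounded uniformly in $z$, and depends
continuously on $z$. Moreover,
\begin{equation}\label{eq-lower}
 S\bigl(1,y_z(1),\hat v_z(1)\bigr)\leq3+\int_{t_0}^1\Lag_z\,dt\leq C_0.
\end{equation}

\smallskip
\noindent\emph{A coincidence.}
Both $v_z(1)$ and $\hat v_z(1)$ lie in the fibre of $E$ over $x_z(1)$.
Transport them back to $E_p$ along $x_z$, and call the results
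$\alpha(z)$ and $\beta(z)$. These maps are continuous and $\beta$ is
bounded. Since $Z$ has compact support, $\alpha(z)=z$ for large $|z|$. The
bounded map $z\mapsto z-\alpha(z)+\beta(z)$ has a fixed point by Brouwer's
theorem. For this $z$ we have $v_z(1)=\hat v_z(1)$.

The function $h(t)=S(t,x_z(t),v_z(t))$ therefore satisfies $h(1)\leq C_0$.
Wherever $h\leq C_1$, we have $h'>-\omega-9$ by \eqref{eq-raise}. If $h$
were at least $C_1$ at some time, it would follow that
$h(1)\geq C_1-\omega-9>C_0$. Thus the whole trajectory lies in
$\mathcal K$, and \eqref{eq-initial} and \eqref{eq-raise} give
\[
 h(1)\geq10+\int_{t_0}^1\Lag_z\,dt.
\]
This contradicts \eqref{eq-lower}.
\end{proof}

\section{Flat strips and completeness}\label{sec-flats}

Inside a leaf closure the foliation is regular. There we can follow the
argument of Perelman and Wilking described in the introduction, with
Ekeland's principle in place of compactness.

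\begin{proposition}\label{prop-leaf}
Under the hypotheses of Proposition~\ref{prop-closure}, the segment
$\gamma_u|_{[0,s_0]}$ is a curve in $L_p$ for every $u\in\N_p$.
\end{proposition}

\begin{proof}
Fix a leaf closure $Q\subset U_c$ that is not a single leaf, and let
$\N_Q$ be the part of $\N$ over $Q$. The segments in question lie in $Q$.
Let $s_1\leq s_0$ be maximal such that $\gamma_u|_{[0,s_1]}$ is vertical
for all $u\in\N_Q$, and suppose that $s_1<s_0$.

Let $T$ be a local quotient of $\F|_Q$ and let $o\in T$. Since $Q$ is
complete, its holonomy pseudogroup is complete \cite{Hae85},
\cite[Appendix D]{Mol88}. Thus, for small $\varepsilon>0$, the ball
$B=B_{3\varepsilon}(o)$ is strongly convex, and every holonomy germ with
source and target in $B$ extends to a holonomy isometry defined on $B$.
The leaves are dense, so near each point of $Q$ the foliation is defined
by a Riemannian submersion $f$ with values in $B_\varepsilon(o)$, obtained
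by holonomy from the given one. The extension property allows us to
continue $f$ along any path of transverse length at most $\varepsilon$.

Put $s_2=\min\{s_0,s_1+\varepsilon\}$. For $u\in\N_Q$ with foot point $x$
and $0\leq s\leq s_2$, continue such an $f$ from $x$ along $\gamma_u$ to a
submersion $\tilde f$ near $\gamma_u(s)$. Define
\[
 \delta(u,s)=d_T\bigl(f(x),\tilde f(\gamma_u(s))\bigr).
\]
By the extension property, this does not depend on $f$. The function
$\delta$ is continuous and bounded. It is not identically zero, by the
choice of $s_1$. Hence $\Theta(u,s)=\delta(u,s)-as$ has positive supremum
for some $0<a<1$.

Give $TM$ the Sasaki metric. Ekeland's principle \cite{Eke74} provides a
point $(u,s)$ of the complete space $\N_Q\times[0,s_2]$ such that
$\Theta(u,s)>0$ and
\begin{equation}\label{eq-ekeland}
 \Theta\leq\Theta(u,s)+\tfrac18a^2\,d\bigl(\,\cdot\,,(u,s)\bigr).
\end{equation}
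In particular, $s>0$ and $\delta(u,s)>0$. Let $w\in H_x\cap T_xQ$ be the
unit vector for which $df(w)$ points directly away from
$\tilde f(\gamma_u(s))$. By (A1) and (A2), there is a curve $u(t)$ in
$\N_Q$ with initial velocity $w^u$. By \eqref{eq-rauch}, the curve
$t\mapsto\gamma_{u(t)}(s-at)$ has initial speed at most $\sqrt{1+a^2}$.
Consequently
\[
 \frac d{dt}\Big|_{t=0}\Theta\bigl(u(t),s-at\bigr)
 \geq1-\sqrt{1+a^2}+a^2\geq\tfrac12a^2.
\]
The curve $(u(t),s-at)$ has initial speed less than two, so this
contradicts \eqref{eq-ekeland}.
\end{proof}

\begin{proposition}\label{prop-propagate}
Under the same hypotheses, $J_w$ is parallel and horizontal on $[0,s_0]$
for all $u\in\N_p$ and $w\in H_p$. Moreover, $\phi_s(\N)$ is admissible
over $U_c$ for $0\leq s\leq s_0$.
\end{proposition}

\begin{proof}
Let $u(t)$ be a curve in $\N$ with initial velocity $w^u$. The distance
from $\gamma_{u(t)}(s)$ to a plaque of $L_p$ around $\gamma_u(s)$ is
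$|t|\,|J_w(s)^H|+o(t)$, where the superscript denotes the horizontal part.
By Proposition~\ref{prop-leaf} and local equidistance, this distance is
locally constant in $s$. Hence $|J_w(s)^H|=|w|$. Since $|J_w(s)|\leq|w|$,
the field $J_w$ is horizontal, and it is parallel by the equality case of
Rauch comparison.

The map $\phi_s$ preserves the leaf of the foot point of each $u\in\N$,
and hence the value of $b$. Thus $\phi_s(\N)$ consists of vertical vectors
and is closed in the unit tangent bundle of $U_c$. The linear isometry
$w\mapsto J_w(s)$ maps $H_p$ onto $H_{\gamma_u(s)}$. By (A2), it maps the
subspace tangent to $\overline L_p$ into, and hence onto, the
corresponding subspace. Since $J_w'(s)=0$, we have
$d\phi_s(w^u)=J_w(s)^{\phi_s(u)}$. The fields $(\phi_s)_*Y$ therefore
satisfy (A1) and (A2) for $\phi_s(\N)$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Fix a dual leaf $L^\#$ and numbers $c,\ell>0$. By \eqref{eq-hyp}, the
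curvature is bounded by some $k\geq1$ on $U_{c+1}\cap B_{\ell+2}(L^\#)$.
Put $s_0=k^{-1/2}$, and let $\N$ be the admissible set of
Lemma~\ref{lem-admissible}. If $js_0\leq\ell$ and $\phi_{js_0}(\N)$ is
admissible over $U_c$, then all its vectors satisfy \eqref{eq-short}. We
may thus apply Propositions~\ref{prop-leaf} and~\ref{prop-propagate}
repeatedly. Since $c$ and $\ell$ are arbitrary and $u$ may be replaced by
$-u$, we conclude the following. For every unit normal $u$ of $L^\#$ at a
point $p$, the whole geodesic $\gamma_u$ lies in $L_p$, and $J_w$ is
parallel and horizontal for every $w\in H_p$.

Let $w\in H_p$ be a unit vector, and let $u(t)$ be the parallel transport
of $u$ along $\gamma_w$. It remains normal to $L^\#$ by
Lemma~\ref{lem-parallel}. Consider
\[
 F(s,t)=\gamma_{u(t)}(s).
\]
The fields $F_s$ and $F_t$ are orthonormal, $F_s$ is vertical, $F_t$ is
horizontal, and $\nabla_sF_s=\nabla_sF_t=0$. By local equidistance, short
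pieces of the curves $F(s,\cdot)$ realize the distance between plaques,
because those of $\gamma_w$ do. These curves are therefore geodesics, and
$F$ is a totally geodesic isometric immersion of $\R^2$. This proves (2).

Fix $s$ and let $\D$ be the image under $\phi_s$ of the unit normal bundle
of $L^\#$. Every horizontal unit speed geodesic through $\gamma_u(s)$ is
of the form $F(s,\cdot)$ for some $w$. Along it, $F_s$ is a parallel
Jacobi field with values in $\D$. Furthermore,
$A_{F_t}F_s=-(\nabla_sF_t)^T=0$. Thus $\D$ satisfies the hypotheses of
Proposition~\ref{prop-criterion}, and $\D\subset N$. This proves (1).
Since the tangent spaces of the dual leaves are spanned by smooth fields
tangent to all dual leaves, $\F^\#$ is a singular Riemannian foliation.

Finally, let $\alpha\colon[0,1)\to L^\#$ be a piecewise smooth curve of
finite length, with limit $q\in M$. Let $r$ be the distance to a small
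plaque of $L_q^\#$ around $q$. Near $q$, the function $r^2$ is smooth, and
its gradient belongs to $N$ by (1). Hence $r\circ\alpha$ is eventually
constant, and so eventually zero. The curve thus ends in this plaque and
converges in $L^\#$. Therefore $L^\#$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Condition \eqref{eq-hyp} holds on a compact manifold.
\end{proof}

\begin{remark}
Condition \eqref{eq-hyp} was used only to choose $s_0$. The potential in
Section~\ref{sec-closures} confines the moving point to a compact part of
$X$, but it does not prevent an unbounded drift along the leaves. Without
a curvature bound along this drift, we have no uniform interval on which
\eqref{eq-rauch} holds.
\end{remark}

\begin{thebibliography}{GKS12}

\bibitem[AR17]{AR17}
M.~M. Alexandrino and M.~Radeschi, \emph{Closure of singular foliations:
the proof of Molino's conjecture}, Compos. Math. \textbf{153} (2017),
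2577--2590.

\bibitem[Bon69]{Bon69}
J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et
unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[Cha84]{Cha84}
M.~Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour
les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris S\'er. I
\textbf{298} (1984), 293--296.

\bibitem[CG72]{CG72}
J.~Cheeger and D.~Gromoll, \emph{On the structure of complete manifolds of
nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem[Eke74]{Eke74}
I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl.
\textbf{47} (1974), 324--353.

\bibitem[GKS12]{GKS12}
S.~Guillermou, M.~Kashiwara, and P.~Schapira, \emph{Sheaf quantization of
Hamiltonian isotopies and applications to nondisplaceability problems},
Duke Math. J. \textbf{161} (2012), 201--245.

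\bibitem[Hae85]{Hae85}
A.~Haefliger, \emph{Pseudogroups of local isometries}, Differential
geometry (Santiago de Compostela, 1984), Res. Notes in Math. 131, Pitman,
1985, 174--197.

\bibitem[LR22]{LR22}
X.~Liu and M.~Radeschi, \emph{Polar foliations on symmetric spaces and
mean curvature flow}, J. Reine Angew. Math. \textbf{791} (2022), 135--155.

\bibitem[Lyt14]{Lyt14}
A.~Lytchak, \emph{Polar foliations of symmetric spaces}, Geom. Funct.
Anal. \textbf{24} (2014), 1298--1315.

\bibitem[MR19]{MR19}
R.~A.~E. Mendes and M.~Radeschi, \emph{A slice theorem for singular
Riemannian foliations, with applications to smooth basic functions},
Trans. Amer. Math. Soc. \textbf{371} (2019), 4931--4949.

\bibitem[Mol88]{Mol88}
P.~Molino, \emph{Riemannian foliations}, Progress in Mathematics 73,
Birkh\"auser, 1988.

\bibitem[Per94]{Per94}
G.~Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll},
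J. Differential Geom. \textbf{40} (1994), 209--212.

\bibitem[SS20]{SS20}
R.~J.~M. e~Silva and L.~D. Speran\c ca, \emph{On the completeness of dual
foliations on nonnegatively curved symmetric spaces}, preprint (2020).

\bibitem[Vit92]{Vit92}
C.~Viterbo, \emph{Symplectic topology as the geometry of generating
functions}, Math. Ann. \textbf{292} (1992), 685--710.

\bibitem[Wie26]{Wie26}
S.~Wiesendorf, \emph{Hyperpolarity of polar foliations of codimension
two}, arXiv:2611.08480 (2026).

\bibitem[Wil07]{Wil07}
B.~Wilking, \emph{A duality theorem for Riemannian foliations in
nonnegative sectional curvature}, Geom. Funct. Anal. \textbf{17} (2007),
1297--1320.

\end{thebibliography}

\end{document}
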